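\documentclass[11pt,leqno]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lmm}[thm]{Lemma}
\newtheorem{prpn}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\kk}{\Bbbk}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\Ext}{\mathrm{Ext}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\pf}[1][]{\noindent{\bf Proof#1.}\hspace{0.5em}}
\newcommand{\epf}{\hfill$\square$\medskip}

\title{Higher rank actions on first homology\\ and a conjecture of Fisher and Whyte}
\author{Claude}
\date{Autonomous unpublished manuscript}

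\begin{document}
\maketitle

\begin{abstract}
Let $M$ be a compact topological manifold whose fundamental group surjects onto $\Z^n$, $n\geq 3$. Suppose that a finite index subgroup of $\SL_n(\Z)$ acts on $M$ by homeomorphisms and induces the standard action on $\Z^n$. We prove that $\dim M\geq n$, as conjectured by Fisher and Whyte. The same sharp bound holds for actions up to homotopy, for strongly irreducible hyperbolic representations of all irreducible higher rank lattices, and for faithful such representations of $\Z^2$.
\end{abstract}

\tableofcontents

\section{Introduction}

A group acting on a manifold $M$ also acts on $H_1(M;\Z)$. A single matrix is easy to realize in this way: every element of $\GL_n(\Z)$ is induced by a diffeomorphism of the $3$-manifold $\#^n(S^1\times S^2)$. A group of matrices is harder, because its relations have to be realized too. This raises the following question.
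\begin{center}
{\it How large must $\dim M$ be if a given group of matrices is induced by an action on $M$?}
\end{center}

For higher rank lattices the question belongs to Zimmer's program, which predicts that these groups have no infinite actions in low dimensions (see \cite{Fis11}). Fisher and Whyte \cite{FW01} studied continuous actions of a finite index subgroup $\Gamma<\SL_n(\Z)$ that are standard on $\pi_1(M)\cong\Z^n$. Assuming an invariant measure of full support and a lifting condition, they built a continuous surjection $M\to\T^n$ which is equivariant under a subgroup of finite index. The measure was later shown to be unnecessary \cite{BRW17}. A continuous surjection can raise dimension, however, and Fisher and Whyte left the following open.

\medskip
\noindent{\bf Conjecture.} {\it If $M$ is a compact manifold with $\pi_1(M)\cong\Z^n$, and a finite index subgroup of $\SL_n(\Z)$ acts continuously on $M$ inducing the standard action on $\pi_1(M)$, then $\dim M\geq n$.}
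\medskip

The conjecture reappears as a question in \cite{Fis11}, and that question is the starting point of the paper of Basu and Farrell \cite{BF15}. They realize each matrix of a congruence subgroup by a diffeomorphism of a product of homotopy spheres, and ask whether this can be done by a group action. We show that on first homology a single commutation relation already forces the dimension to be large.

Call a subgroup of $\GL_n(\Z)$ {\it strongly irreducible} if each of its finite index subgroups acts irreducibly on $\Q^n$. Say that commuting matrices $a,b\in\GL_n(\Z)$ form a {\it higher rank pair} if they have a common eigenvector in $\C^n$ whose eigenvalues $\alpha,\beta$ are multiplicatively independent, and no Galois conjugate of $\alpha$ lies on the unit circle. An {\it action up to homotopy} on a space is a homomorphism to its group of homotopy classes of self-homotopy equivalences. Manifolds are topological and connected, and may have boundary.

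\medskip
\noindent{\bf Theorem.} {\it Let $\Gamma<\GL_n(\Z)$ be strongly irreducible and contain a higher rank pair. Suppose that $\Gamma$ acts up to homotopy on a compact manifold $M$, and that there is an equivariant surjection $\rho:\pi_1(M)\to\Z^n$. Then $\dim M\geq n$. If $M$ is closed, $\dim M=n$ and $\ker\rho$ is finitely generated, then $M$ is orientable and the map $M\to\T^n$ inducing $\rho$ has degree $\pm1$.}
\medskip

For $C^2$ actions on closed manifolds, the conjecture follows from the solution of Zimmer's conjecture \cite{BFH20} and the classification of actions in dimension $n-1$ \cite{BRW24}. Those arguments rely on derivatives. The closest earlier results for homeomorphisms concern special spaces: surfaces \cite{FM98}, irreducible $3$-manifolds \cite{FS00}, and aspherical manifolds acted on by the full group $\SL_n(\Z)$, whose torsion is available \cite{Ye18}. For graphs there is \cite{BW11}. For abelian groups, Katok and Rodriguez Hertz \cite{KRH16} obtained topological restrictions from smooth actions of maximal rank and positive entropy. We need no regularity, invariant measure, torsion or fixed point.

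The Theorem combines Theorems \ref{dim} and \ref{deg}, and the conjecture is Corollary \ref{FW}. The group $\Gamma$ can be as small as $\Z^2$ (Corollary \ref{comm}). Theorem \ref{arith} treats arithmetic groups. For example, if a finite index subgroup of $\SL_n(\Z)$, $n\geq3$, acts by homeomorphisms on a compact manifold of dimension less than $n$, then it acts on first homology through a finite group.

The proof studies the homology of the $\Z^n$-cover of $M$ as a module over a Laurent polynomial ring. We show that these modules are projective up to pieces of finite length (Theorem \ref{alg}). To do so we attach a compact set to each element of a module, by a limit modelled on Franks's construction of semiconjugacies \cite{Fra70}. Berend's generalization \cite{Ber83} of Furstenberg's $\times2,\times3$ theorem forces this set to be finite. The resulting Proposition \ref{descent} is an analogue, for toral automorphisms, of the theorem of Sch\"afke and Singer \cite{SS19} on pairs of Mahler systems in one variable. Its proof is different.

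Our results concern first homology. They do not settle Zimmer's conjecture for homeomorphisms, or the question of Basu and Farrell for spheres of dimension greater than one. We also do not know whether the condition on the conjugates of $\alpha$ can be dropped. If it can, Theorem \ref{arith} holds without its hypotheses (i) and (ii).

\section{Modules over Laurent polynomial rings}

Let $\kk$ be any field and $L$ a free abelian group of rank $n$. Let $R=\kk[L]$ be the group ring, with monomials $x^y$ for $y\in L$. An element $g\in\GL(L)$ acts on $R$ by $g(x^y)=x^{gy}$. For an $R$-module $H$ we put $H^*=\Hom_R(H,R)$. A {\it $g$-automorphism} of $H$ is an additive bijection $\hat g$ with $\hat g(pe)=g(p)\hat g(e)$ for all $p\in R$, $e\in H$.

\begin{defn}
A finitely generated $R$-module $H$ has {\it higher rank} if
\begin{enumerate}
\item[(a)] the group of those $g\in\GL(L)$ for which $H$ has a $g$-automorphism is strongly irreducible;
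\item[(b)] for some higher rank pair $a,b$ there are an $a$-automorphism $\hat a$ and a $b$-automorphism $\hat b$ of $H$ with $\hat a\hat b=x^t\hat b\hat a$ for some $t\in L$.
\end{enumerate}
\end{defn}

\begin{thm}\label{alg}
If $H$ has higher rank, then $H^{**}$ is projective, and the natural map $H\to H^{**}$ has finite dimensional kernel and cokernel. Consequently $\Ext^p_R(H,R)=0$ for $1\leq p\leq n-2$.
\end{thm}

We use two classical results.

\medskip
\noindent{\bf Bergman's theorem} \cite{Bgm71}. {\it A nonzero ideal of $R$ which is invariant under a strongly irreducible subgroup of $\GL(L)$ has finite codimension over $\kk$.}

\medskip
\noindent{\bf Berend's theorem} \cite{Ber83}. {\it Let $A$ be an abelian group of automorphisms of a torus. Assume that for some element of $A$ all positive powers have irreducible characteristic polynomial, that every common complex eigenvector is expanded by some element of $A$, and that $A$ contains a copy of $\Z^2$. Then every proper closed $A$-invariant subset is finite.}
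\medskip

We first extract from a higher rank pair a torus to which Berend's theorem applies.

\begin{lmm}\label{torus}
Let $a,b\in\GL(L)$ be a higher rank pair. After replacing $a$ and $b$ by nonzero powers, $A=\langle a,b\rangle\cong\Z^2$ acts on a real vector space $V$, and there is an equivariant homomorphism $w:L\to V$ onto a lattice $\Lambda$ of full rank, with the following properties.
\begin{enumerate}
\item[\textup{(1)}] There is an $A$-invariant splitting $V=V^-\oplus V^+$ such that $a$ contracts $V^-$ and expands $V^+$. Moreover $\dim V^-\geq2$, and the projection $\Lambda\to V^-$ is injective.
\item[\textup{(2)}] A proper closed subset of $V/\Lambda$ which is invariant under a finite index subgroup of $A$ is finite.
\end{enumerate}
\end{lmm}

\pf Choose $m\geq1$ so that $F=\Q(\alpha^m,\beta^m)$ has the least possible degree, and replace $a,b$ by their $m$-th powers. The eigenvalues give an injective homomorphism $\lambda$ from $A$ to the units of $F$. By the choice of $m$, the image of every finite index subgroup of $A$ generates $F$.

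The transposes of $a$ and $b$ have a common eigenvector with the same eigenvalues, and it can be chosen over $F$. This is a nonzero homomorphism $w:L\to F$ with $w(gy)=\lambda(g)w(y)$. The rational span of $w(L)$ is stable under multiplication by $F$, so it equals $F$. Hence $\Lambda=w(L)$ is a lattice in $V=F\otimes_\Q\R$.

The space $V$ is the product of the archimedean completions of $F$. Let $V^-$ and $V^+$ be the products of those in which $|\lambda(a)|<1$ and $|\lambda(a)|>1$ respectively. By hypothesis $V=V^-\oplus V^+$. Both summands are nonzero because $\lambda(a)$ is a unit, so $F$ injects into each. Since $F$ has two independent units, $\dim V\geq3$. Inverting $a$ if necessary, we obtain (1).

Let $A'<A$ have finite index, and let $\sigma\neq\sigma'$ be complex embeddings of $F$. The elements $g\in A'$ for which $\sigma\lambda(g)/\sigma'\lambda(g)$ is a root of unity form a subgroup. It has infinite index, for otherwise $\sigma\lambda$ and $\sigma'\lambda$ would agree on a subgroup of finite index. Finitely many subgroups of infinite index do not cover $\Z^2$. So there is $g\in A'$ such that each positive power of $\lambda(g)$ generates $F$. This is the first hypothesis of Berend's theorem. The second is supplied by the powers of $a$, and the third by the injectivity of $\lambda$. \epf

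Put $B=\kk[\ker w]$. This subring is $A$-invariant, and $R$ is a Laurent polynomial ring over $B$ in $\dim V$ variables. The main step is the following.

\begin{prpn}\label{descent}
In the setting of Lemma \ref{torus}, let $E$ be a finitely generated reflexive $R$-module on which $A$ acts, each $g$ acting by a $g$-automorphism. Then $E\cong R\otimes_BE_0$ for some $B$-module $E_0$.
\end{prpn}

We prove this in \S\ref{supp}, after deducing the theorem from it.

\medskip
\pf[ of Theorem \ref{alg}] Put $E=H^{**}$, a reflexive module. The kernel $T$ and cokernel $T'$ of $H\to E$ are finitely generated torsion modules, and so is $\bigoplus_{p\geq1}\Ext^p_R(E,R)$. A $g$-automorphism of $H$ induces one of each of these modules, so $g$ preserves their annihilators. By Bergman's theorem all three are finite dimensional. In particular, the set of primes at which $E$ is not free is finite. We show that it is empty.

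We may assume that $E$ has rank $r>0$. We first make $\hat a$ and $\hat b$ commute on $E$. The module $(\bigwedge^rE)^{**}$ is reflexive of rank one over a unique factorization domain, so it is free on one generator $\omega$. Thus
\[
\hat a\omega=c_1x^{y_1}\omega,\qquad \hat b\omega=c_2x^{y_2}\omega
\]
with $c_i\in\kk^\times$ and $y_i\in L$. Replace $L$ by $\frac1rL$ and extend scalars. The new ring is free of finite rank over the old one. So $E$ remains reflexive, it is still free at all but finitely many primes, and it suffices to prove that the new module is projective. Now replace $\hat a$ by $x^{-y_1/r}\hat a$ and $\hat b$ by $x^{-y_2/r}\hat b$. These maps multiply $\omega$ by constants and still commute up to a monomial $x^t$. Evaluating on $\omega$ gives $x^{rt}=1$, so they commute.

After passing to powers, Proposition \ref{descent} gives $E\cong R\otimes_BE_0$. By faithful flatness $E_0$ is finitely generated, and $E$ is free at a prime $\mathfrak p$ exactly when $E_0$ is free at $\mathfrak p\cap B$. Infinitely many primes of $R$ lie over each prime of $B$. Hence $E$ is free at every prime, and so is projective.

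Finally, a module of finite length has $\Ext^p_R(-,R)=0$ for $p<n$. Since $E$ is projective, $\Ext^p_R(H/T,R)\cong\Ext^{p+1}_R(T',R)$ for $p\geq1$. The exact sequence
\[
\Ext^p_R(H/T,R)\longrightarrow\Ext^p_R(H,R)\longrightarrow\Ext^p_R(T,R)
\]
gives the last assertion. \epf

\subsection{The canonical support}\label{supp}

Let $E$ be as in Proposition \ref{descent}. Write $v=v^-+v^+$ for the splitting of $v\in V$, and $S^-$ for the projection of a set $S\subset V$ to $V^-$. We give $V$ the maximum of the absolute values of its factors as norm. Then there is $\theta<1$ with $|av|\leq\theta|v|$ on $V^-$.

For $p=\sum c_yx^y\in R$ put $S(p)=\{w(y):c_y\neq0\}\subset\Lambda$. Fix generators $\xi_1,\dots,\xi_m$ of $E^*$, and for $e\in E$ put
\[
S(e)=S(\xi_1(e))\cup\dots\cup S(\xi_m(e)).
\]
This finite set is empty only for $e=0$. It depends on the chosen generators, and the next lemma removes that dependence.

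\begin{lmm}\label{K}
There are a constant $c$ and compact sets $K(e)\subset V^-$, for $e\in E$, such that:
\begin{enumerate}
\item[\textup{(1)}] $K(0)=\emptyset$, and for $e\neq0$ the set $K(e)$ is nonempty and within Hausdorff distance $c$ of $S(e)^-$;
\item[\textup{(2)}] $K(e+e')\subset K(e)\cup K(e')$, and $K(pe)\subset K(e)$ for $p\in B$;
\item[\textup{(3)}] $K(x^ye)=w(y)^-+K(e)$ for $y\in L$;
\item[\textup{(4)}] $K(ge)=gK(e)$ for $g\in A$.
\end{enumerate}
\end{lmm}

\pf Let $g\in A$. The map $e\mapsto g^{-1}(\xi_i(ge))$ is $R$-linear, so it equals $\sum_jp_{ij}\xi_j$ for some $p_{ij}\in R$. Hence $S(ge)\subset gS(e)+P$, where the finite set $P$ does not depend on $e$. Applying this to $g^{-1}$ as well, we find a constant $C_g$ such that
\begin{equation}\label{coarse}
d_H\big(S(ge),gS(e)\big)\leq C_g\qquad\text{for all }e\neq0,
\end{equation}
where $d_H$ is the Hausdorff distance. Put $S_k(e)=a^kS(a^{-k}e)^-$. By \eqref{coarse},
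\[
d_H\big(S_k(e),S_{k+1}(e)\big)\leq C_a\theta^k.
\]
So $S_k(e)$ converges to a nonempty compact set $K(e)$, and (1) holds with $c=C_a/(1-\theta)$. Properties (2) and (3) hold for each $S_k$ and pass to the limit. Since $g$ commutes with $a$ on both $E$ and $V$, \eqref{coarse} also gives $d_H(S_k(ge),gS_k(e))\leq C_g\theta^k$. This proves (4). \epf

It follows from (2) that $K(e)$ and $K(e+e')$ agree outside $K(e')$. The higher rank hypothesis enters through the next lemma.

\begin{lmm}\label{finite}
The set $K(e)$ is finite for every $e\in E$.
\end{lmm}

\pf[ of Proposition \ref{descent}] For $z\in V^-$ let $E_z=\{e\in E:K(e)\subset\{z\}\}$. By Lemma \ref{K} these are $B$-submodules, their sum is direct, and $x^yE_z=E_{z+w(y)^-}$. We claim that they span $E$.

The relations among $\xi_1,\dots,\xi_m$ are generated by finitely many relations $\sum_jq_{lj}\xi_j=0$. Choose $c'$ bounding the norms of all points of the sets $S(q_{lj})$. Let $e\neq0$, and write $K(e)=\{z_1,\dots,z_s\}$ by Lemma \ref{finite}. The group $A$ permutes the $E_z$, so we may replace $e$ by $a^{-k}e$ with $k$ large. We may therefore assume that the points $z_i$ are at mutual distance greater than $4c+2c'$.

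By Lemma \ref{K}(1) we can write $\xi_j(e)=\sum_ip_{ij}$, where $S(p_{ij})^-$ lies in the closed $c$-ball around $z_i$. For fixed $l$, the Laurent polynomials
\[
\sum_jq_{lj}p_{ij},\qquad i=1,\dots,s,
\]
add up to zero, and no two of them have a monomial in common. So each is zero. Hence $\xi_j\mapsto p_{ij}$ defines an element $e_i\in E^{**}=E$, and $e=\sum_ie_i$.

The set $K(e_i)$ lies in the closed $2c$-ball around $z_i$, and these balls are disjoint. Since also $K(e_i)\subset K(e)\cup\bigcup_{i'\neq i}K(e_{i'})$, we get $e_i\in E_{z_i}$. This proves the claim.

By Lemma \ref{torus}(1), the group $\Lambda\cong L/\ker w$ acts freely on $V^-$ by translations. Let $E_0$ be the sum of the $E_z$ as $z$ runs over representatives of the orbits. Then the natural map $R\otimes_BE_0\to E$ is an isomorphism. \epf

\pf[ of Lemma \ref{finite}] Fix generators $u_1,\dots,u_N$ of $E$. For $Q\subset V$, let $E[Q]$ be the $\kk$-span of the elements $x^yu_j$ with $w(y)\in Q$. It is a $B$-module, and it is finitely generated when $Q$ is bounded. For $v\in V$ and $s>0$ consider the slab
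\[
D(v,s)=\{t\in V:|t^+-v^+|\leq s\}.
\]
Writing $\partial$ for the topological boundary in $V^-$, put
\[
Z_s=\big\{v\in V:\ v^-\in\partial K(e')\text{ for some }e'\in E[D(v,s)]\big\}.
\]
By Lemma \ref{K}(3), this set is invariant under translation by $\Lambda$.

\medskip
\noindent{\it Step 1: $Z_s$ is not dense in $V$.} Let $U_0$ be the open unit ball of $V^-$. Choose $c''$ bounding the norms of all points of the sets $K(u_j)$, and put
\[
Q=\{t\in V:\ |t^+|\leq s+1,\ |t^-|\leq c''+1\}.
\]
If $|w(y)^-|>c''+1$, then $K(x^yu_j)$ misses $U_0$. Discarding such terms, we see that for each $e'\in E[D(0,s+1)]$ there is $e''\in E[Q]$ with $K(e')\cap U_0=K(e'')\cap U_0$.

For a nonempty open set $U\subset U_0$, let
\[
\mathcal N(U)=\{e''\in E[Q]:K(e'')\cap U=\emptyset\}.
\]
This is a submodule of the Noetherian $B$-module $E[Q]$. Choose $U$ so that $\mathcal N(U)$ is maximal. Suppose that $\partial K(e'')$ meets $U$ for some $e''\in E[Q]$. Then $U'=U\setminus K(e'')$ is open and nonempty, and $\mathcal N(U')$ contains both $\mathcal N(U)$ and $e''$. Since $e''\notin\mathcal N(U)$, this contradicts maximality. Therefore the open set $\{v:v^-\in U,\ |v^+|<1\}$ is disjoint from $Z_s$.

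\medskip
\noindent{\it Step 2: an invariant subset of the torus.} Let $e\neq0$ and put $Y=\partial K(e)$, a compact subset of $V^-\subset V$. Choose $k$ so large that $g_1=a^{-k}$ and $g_2=a^{-k}b$ both expand $V^-$ and both have norm at most $\frac12$ on $V^+$. Expressing each $g_iu_j$ in terms of the generators, we find a finite set $P$ with $g_iE[Q]\subset E[g_iQ+P]$ for all $Q\subset V$. So for $s$ large, $E[D(0,s)]$ contains $e$ and is mapped into itself by $g_1$ and $g_2$.

Let $\Sigma$ be the monoid generated by $g_1$ and $g_2$. We have $D(v,s)=D(0,s)$ for $v\in V^-$. Hence
\[
gY=\partial K(ge)\subset Z_s\qquad\text{for all }g\in\Sigma.
\]
Let $Z$ be the closure of the image of $\Sigma Y$ in $V/\Lambda$. Then $g_iZ\subset Z$, and $Z\neq V/\Lambda$ by Step 1. Put $h=g_1g_2$ and
\[
\Omega=\bigcap_{j\geq0}h^jZ,
\]
a decreasing intersection of compact sets. We have $h\Omega=\Omega$ and $g_i\Omega\subset\Omega$, so $g_i\Omega=\Omega$. The group $\langle g_1,g_2\rangle$ has finite index in $A$, so $\Omega$ is finite by Lemma \ref{torus}(2). Its points are periodic under the hyperbolic automorphism $h$, and hence rational. Thus $\Omega\subset\Lambda'/\Lambda$, where $\Lambda'=\frac1q\Lambda$ for some integer $q\geq1$.

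\medskip
\noindent{\it Step 3: conclusion.} Choose $\varepsilon>0$ so that $(\|h\|+1)\varepsilon$ is less than the norm of every nonzero vector of $\Lambda'$. By compactness there is $j_0$ such that $h^jZ$ lies in the $\varepsilon$-neighbourhood of $\Omega$ for all $j\geq j_0$. For $z\in Y$ and $j\geq j_0$, write
\[
h^jz=t_j+v_j,\qquad t_j\in\Lambda',\quad|v_j|<\varepsilon.
\]
The vector $hv_j-v_{j+1}=t_{j+1}-ht_j$ lies in $\Lambda'$, so it vanishes by the choice of $\varepsilon$. Hence $v_{j_0}$ has a bounded forward orbit under $h$, which forces $v_{j_0}\in V^+$. So $z$ is the projection to $V^-$ of
\[
h^{-j_0}t_{j_0}=z-h^{-j_0}v_{j_0}\in\Lambda'.
\]
The norm of this lattice point is bounded independently of $z$. Therefore $Y$ is finite.

Since $\dim V^-\geq2$, the set $V^-\setminus Y$ is connected. Its subset $K(e)\setminus Y$ is open, closed and bounded, so it is empty. Thus $K(e)=Y$ is finite. \epf

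\section{Subgroups realized by homotopy equivalences}

Let $X$ be a connected space with the homotopy type of a finite CW complex. Compact topological manifolds are such spaces \cite{Wes77}. Let $\rho:\pi_1(X)\to L=\Z^n$ be a surjection, with associated cover $\hat X$ and classifying map $\varphi:X\to\T^n$. A self-homotopy equivalence $f$ of $X$ {\it induces} $g\in\GL_n(\Z)$ if $\rho\circ f_*=g\circ\rho$. Since $L$ is abelian, this needs no base point. Adapting the notation of \cite{BF15}, we write $h\mathfrak R(X,\rho)$ for the group of all matrices induced in this way.

\begin{defn}
The pair $(X,\rho)$ has {\it higher rank} if $h\mathfrak R(X,\rho)$ is strongly irreducible, and some higher rank pair is induced by self-homotopy equivalences $f,f'$ with $f\circ f'\simeq f'\circ f$.
\end{defn}

This holds under the hypotheses of the Theorem in the introduction. Note that only one relation has to be realized on $X$.

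\begin{lmm}\label{cover}
If $(X,\rho)$ has higher rank, then so does each $R$-module $H_q(\hat X;\kk)$.
\end{lmm}

\pf These modules are finitely generated because $R$ is Noetherian. A homotopy equivalence $f$ inducing $g$ lifts to a homotopy equivalence $\hat f$ of $\hat X$, and $\hat f\circ y=(gy)\circ\hat f$ for each deck transformation $y\in L$. So $\hat f$ induces a $g$-automorphism of $H_q(\hat X;\kk)$. A homotopy from $f\circ f'$ to $f'\circ f$ lifts to a homotopy from $\hat f\circ\hat f'$ to $t\circ\hat f'\circ\hat f$ for some $t\in L$. \epf

We regard $R$ as a local coefficient system on $X$ and on $\T^n$. Recall that $H^n(\T^n;R)=\Ext^n_R(\kk,R)$ is the trivial module $\kk$.

\begin{prpn}\label{edge}
Let $(X,\rho)$ have higher rank, and suppose that $H_{n-1}(\hat X;\kk)$ is a torsion $R$-module. Then $\varphi^*:H^n(\T^n;R)\to H^n(X;R)$ is injective.
\end{prpn}

\pf Consider the universal coefficient spectral sequence
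\[
E_2^{p,q}=\Ext^p_R\big(H_q(\hat X;\kk),R\big)\ \Longrightarrow\ H^{p+q}(X;R).
\]
Since $H_0(\hat X;\kk)=\kk$, the map $\varphi^*$ is the edge homomorphism from $E_2^{n,0}$. The differentials that can hit this term start at $E_r^{n-r,r-1}$ with $2\leq r\leq n$. For $r<n$ this group vanishes by Lemma \ref{cover} and Theorem \ref{alg}. For $r=n$ it is a subgroup of $\Hom_R(H_{n-1}(\hat X;\kk),R)=0$. \epf

\begin{thm}\label{dim}
Let $(X,\rho)$ have higher rank. If $X$ is a compact manifold, then $\dim X\geq n$. If $X$ is a finite CW complex, then $\dim X\geq n-1$.
\end{thm}

\pf Suppose that $X$ is a compact manifold of dimension less than $n$. Then $\hat X$ is a connected noncompact manifold of dimension at most $n-1$, so $H_{n-1}(\hat X;\kk)=0$. Also $H^n(X;R)=0$. This contradicts Proposition \ref{edge}. The same two groups vanish for a CW complex of dimension at most $n-2$. \epf

\begin{thm}\label{deg}
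Let $(M,\rho)$ have higher rank, where $M$ is a closed $n$-manifold and $\ker\rho$ is finitely generated. Then $M$ is orientable and $\varphi:M\to\T^n$ has degree $\pm1$.
\end{thm}

\pf Let $\epsilon:\pi_1(M)\to\{\pm1\}$ be the orientation character, and denote twisting by $\epsilon$ with a superscript. The module $H_1(M;R^\epsilon)=H_1(\ker\rho;\kk^\epsilon)$ is finite dimensional over $\kk$, so it has rank zero over $R$. By Poincar\'e duality over the fraction field of $R$, the module $H_{n-1}(\hat M;\kk)=H_{n-1}(M;R)$ also has rank zero. So Proposition \ref{edge} embeds the trivial module $\kk$ in
\[
H^n(M;R)\cong H_0(M;R^\epsilon)=R\big/\big(x^{\rho(\gamma)}-\epsilon(\gamma):\gamma\in\pi_1(M)\big).
\]
The right side has dimension at most one, so this embedding is an isomorphism and $\epsilon(\gamma)=1$ in $\kk$ for all $\gamma$. Taking $\kk=\Q$ shows that $M$ is orientable.

By duality, the augmentation $R\to\kk$ now induces an isomorphism on $H^n$ for both $M$ and $\T^n$. Hence $\varphi^*:H^n(\T^n;\kk)\to H^n(M;\kk)$ is an isomorphism. This holds for every field $\kk$, so the degree is $\pm1$. \epf

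\begin{cor}\label{FW}
The conjecture of Fisher and Whyte is true.
\end{cor}

\pf For $n\leq2$ the fundamental group alone forces $\dim M\geq n$. For $n\geq3$, a finite index subgroup $\Gamma<\SL_n(\Z)$ is strongly irreducible. Let two independent units of a totally real cubic field act by multiplication on its ring of integers $\Z^3$, and trivially on $\Z^{n-3}$. Suitable powers of these two matrices lie in $\Gamma$ and form a higher rank pair. Now apply Theorem \ref{dim}. \epf

\begin{cor}\label{comm}
Let two self-homotopy equivalences of a compact manifold $M$ commute up to homotopy. Suppose that on $H_1(M;\Z)/\text{torsion}$ they induce a higher rank pair, with eigenvalues $\alpha,\beta$. Then
\[
\dim M\ \geq\ \min_{m\geq1}\,[\Q(\alpha^m,\beta^m):\Q].
\]
\end{cor}

\pf Compose the Hurewicz map with the surjection $w$ of Lemma \ref{torus}. The rank of $\Lambda$ is the right side of the inequality. The group $A$ is strongly irreducible on $\Lambda$, because the image of each finite index subgroup generates $F$. Its generators form a higher rank pair on $\Lambda$, so Theorem \ref{dim} applies. \epf

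We turn to arithmetic groups. Let $\mathbf G$ be a connected, simply connected, $\Q$-simple semisimple group of real rank at least two, and let $\Gamma<\mathbf G(\Q)$ be an arithmetic subgroup. Up to finite index and finite kernels, every irreducible higher rank lattice has this form. By Margulis superrigidity \cite[Chapter VIII]{Mar91}, every finite dimensional representation of $\Gamma$ over $\Q$ agrees on a finite index subgroup with a $\Q$-rational representation of $\mathbf G$. So an action of $\Gamma$ on $M$ up to homotopy makes $H_1(M;\Q)$ a representation of $\mathbf G$.

\begin{thm}\label{arith}
Let $\Gamma$ act up to homotopy on a compact manifold $M$, and let $W$ be a nontrivial $\Q$-irreducible summand of $H_1(M;\Q)$. Then $\dim M\geq\dim W$, provided that one of the following holds:
\begin{enumerate}
\item[\textup{(i)}] $W$ is hyperbolic, that is, some element of $\mathbf G(\R)$ has no eigenvalue of modulus one on $W$;
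\item[\textup{(ii)}] $\mathbf G$ contains a $\Q$-simple semisimple subgroup of rank at least two which splits over $\R$.
\end{enumerate}
Condition \textup{(ii)} holds whenever $\mathbf G$ splits over $\R$ or has $\Q$-rank at least two.
\end{thm}

\pf Pass to the finite index subgroup on which the two representations agree, and let $L$ be the projection of $H_1(M;\Z)$ to $W$. By Borel density, $\Gamma$ is strongly irreducible on $L$. By Theorem \ref{dim} it suffices to find a higher rank pair in $\Gamma$.

Let $\mathbf H=\mathbf G$ in case (i), and let $\mathbf H$ be the given subgroup in case (ii). By Prasad and Rapinchuk \cite{PR03}, $\mathbf H$ has a maximal $\Q$-torus $\mathbf T$ which has no proper nontrivial $\Q$-subtorus and contains a maximal $\R$-split torus $\mathbf S$ of $\mathbf H$. Then $\mathbf T$ is anisotropic over $\Q$. So $\Delta=\Gamma\cap\mathbf T(\Q)$ is cocompact in $\mathbf T(\R)$ and has rank $\dim\mathbf S\geq2$. Every element of infinite order in $\Delta$ generates a Zariski dense subgroup of $\mathbf T$. Hence each nontrivial character of $\mathbf T$ is injective on torsion-free subgroups of $\Delta$.

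The representation $W$ has finite kernel, so $\mathbf T$ has a nontrivial weight $\chi$ on it. The Galois conjugates $\chi'$ of $\chi$ are again nontrivial weights, and none of them is trivial on $\mathbf S$. In case (ii) this is because $\mathbf S=\mathbf T$. In case (i) it is because the hyperbolic part of any element of $\mathbf G(\R)$ is conjugate into $\mathbf S(\R)$. By cocompactness, each $\log|\chi'|$ is a nonzero homomorphism on $\Delta$. Choose $a\in\Delta$ outside their finitely many kernels, and choose $b\in\Delta$ with $\langle a,b\rangle\cong\Z^2$. These form a higher rank pair on $L$, with eigenvalues $\chi(a)$ and $\chi(b)$.

For the last assertion, $\mathbf G$ contains a $\Q$-split simple subgroup whose rank is the $\Q$-rank of $\mathbf G$ \cite[\S7]{BT65}. \epf

The nontrivial representations of $\SL_n$ have dimension at least $n$, and those of $\mathrm{Sp}_{2g}$ have dimension at least $2g$. This gives the following.

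\begin{cor}
Let $\Gamma$ have finite index in $\SL_n(\Z)$ with $n\geq3$, or in $\mathrm{Sp}_{n}(\Z)$ with $n=2g\geq4$. Every action of $\Gamma$ by homeomorphisms on a compact manifold $M$ of dimension less than $n$ has finite image in $\GL(H_1(M;\Q))$.
\end{cor}

\begin{rem}
The bounds are sharp. The torus attains them in Theorems \ref{dim} and \ref{arith}. The punctured torus is homotopy equivalent to a complex of dimension $n-1$, which attains the second bound in Theorem \ref{dim}.

The commutation relation is needed, since $h\mathfrak R=\GL_n(\Z)$ for $\#^n(S^1\times S^2)$. Strong irreducibility is needed, as $\T^3\#\T^3$ shows. In Theorem \ref{deg} some hypothesis on $\ker\rho$ is needed, since $\SL_n(\Z)$ acts on the blow-up $\T^n\#\,\R\mathrm P^n$ \cite{KL96}, which is not orientable for even $n$.
\end{rem}

\begin{rem}
Theorem \ref{alg} also obstructs actions on manifolds of large dimension. For $n\geq4$ and $d\geq5$, let $M$ be the boundary of a regular neighbourhood of the $2$-skeleton of $\T^n$ in $\R^{d+1}$. Then $\pi_1(M)=\Z^n$, and $H=H_2(\hat M;\kk)$ is a third syzygy of $\kk$ over $R$. So $\Ext^{n-3}_R(H,R)\cong\kk$. By Lemma \ref{cover} and Theorem \ref{alg}, no finite index subgroup of $\SL_n(\Z)$ acts on $M$ with the standard action on $\pi_1(M)$, even up to homotopy.
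\end{rem}

\end{document}
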